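\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Graphs having finitely many quantum symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to any finite graph two numbers $\zeta,\hat\zeta\in[0,1)$, computed from its coherent algebra. We prove that the quantum automorphism group is finite if $\zeta+\hat\zeta<1$, and has amenable dual if $\zeta+\hat\zeta=1$. The constant $1$ is optimal for finiteness. It follows that a transitive quantum permutation group of prime degree is either doubly transitive or finite. The analogous condition on the $2$-boxes of an irreducible subfactor implies finite depth, which extends the case of index less than $4$.
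\end{abstract}

\maketitle

\section*{Introduction}

A finite set can have infinitely many quantum symmetries. Wang showed in \cite{wa} that the quantum permutations of $n$ points form a compact quantum group $S_n^+$, in the sense of Woronowicz \cite{wo}, which is infinite as soon as $n\geq 4$. Each graph on $n$ vertices determines a quantum subgroup of $S_n^+$, its quantum automorphism group \cite{ba3}.

The basic problem is to read the size of this quantum group from the graph. Three series of examples show what has to be explained:
\begin{enumerate}
\item The edgeless graph $X_n$. The quantum group is finite exactly when $n<4$. As shown in \cite{ba1}, this is the same number $4$ as in Jones' index theorem \cite{jo}.
\item The cycle $C_n$. The quantum group is finite exactly when $n\neq 4$, see \cite{ba2}.
\item The hypercube $Q_m$, with $m\geq 2$. The quantum group is a twist of $O_m$, see \cite{hyp}. It is infinite, with amenable dual.
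\end{enumerate}

Finiteness has mostly been obtained by showing that there is no quantum symmetry at all, for graphs with a known classical structure. Banica, Bichon and Chenevier did this in \cite{bbc} for circulant graphs of prime order $p>6^{\varphi(k)}$, where $k$ is the order of the multiplier group. Their result was extended by Chassaniol \cite{ch}, and by Marashdeh \cite{ma}, who lowered the bound to $p>(k-1)(k-2)+2$. Schmidt \cite{sc1} treated several families of distance-transitive graphs. On the other hand, finite non-classical quantum automorphism groups exist \cite{rs}, and van Dobben de Bruyn and Slofstra \cite{ds} proved that both finiteness and lack of quantum symmetry are undecidable.

The introduction of \cite{bbc} asks for results that go beyond prime orders, beyond circulant graphs, and eventually to arbitrary quantum subgroups of $S_n^+$. We prove here a finiteness criterion in that generality.

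The criterion involves two numbers, attached to the canonical colouring of the pairs of vertices. The number $\zeta$ is the largest proportion of vertices which fail to tell two given vertices apart. The number $\hat\zeta$ is its Fourier dual. Both are found by linear algebra. We show that the quantum group is finite when
$$\zeta+\hat\zeta<1,$$
with an explicit bound on its order, and that its dual is amenable when equality holds. For $X_n$ the inequality says that $n<4$, and for $C_n$ it says that $n\neq 4$. Each $Q_m$ gives equality.

No classical automorphism is needed, and this leads to the following consequences:
\begin{enumerate}
\item A transitive quantum permutation group of prime degree is doubly transitive or finite. This is a quantum counterpart of Burnside's theorem on groups of prime degree.
\item Every conference graph, and more generally every pseudocyclic association scheme with at least two classes, has a finite quantum automorphism group.
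\item For graphs satisfying the inequality, all irreducible quantum isomorphisms are finite dimensional. Quantum symmetry and quantum isomorphism are decidable for these graphs.
\end{enumerate}

The word ``finite'' in the criterion cannot be replaced by ``classical'': we construct non-classical quantum permutation groups with $\zeta+\hat\zeta$ arbitrarily small. In Burnside's theorem the second alternative is a group of affine maps of $\mathbb Z_p$. We do not settle whether this stronger conclusion holds in (1).

The proof is a curvature argument. We show that the colouring imposes a gradient estimate of Bakry--\'Emery type \cite{be} on the random walk on the dual quantum group, and we deduce a bound on its diameter. The second step follows a known pattern, see Liu, M\"unch and Peyerimhoff \cite{lmp} for graphs, and Wirth and Zhang \cite{wz} for quantum Markov semigroups. The new point is the first step. The closest earlier criterion that we know of is the quantum version of \.Zuk's spectral condition, due to Vaes and Valvekens \cite{vv}, whose conclusion is property (T).

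One of the motivations in \cite{bbc} is the $2$-box problem of Bisch and Jones \cite{bj}, which concerns the constraints that the $2$-boxes put on a subfactor. Our argument applies there as well. It gives a condition on the $2$-boxes which forces finite depth, with no restriction on the index and no assumption on the $3$-boxes.

Sections 1--2 contain the definitions and examples. The gradient estimate is proved in 3, and the main result in 4. The non-classical examples are in 5, and subfactors are discussed in 6.

\section{Magic unitaries and coherent algebras}

We fix $n\geq 2$. We denote by $I$ and $J$ the identity matrix and the all-one matrix in $M_n=M_n(\C)$, and by $\circ$ the entrywise product.

\begin{definition}
A magic unitary on a Hilbert space $H\neq 0$ is a matrix $u\in M_n(B(H))$ whose entries are projections, with sum $1$ on each row and each column.
\end{definition}

Distinct entries on the same row or column are then orthogonal, and $u$ is unitary.

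\begin{definition}
A coherent algebra is a $*$-subalgebra $\M\subset M_n$ which contains $I,J$ and is stable under $\circ$. It is called homogeneous if all its diagonal matrices are scalar.
\end{definition}

Such an algebra has a unique basis of $0$-$1$ matrices $d_i$ with sum $J$. The colour $c(x,y)$ of a pair is the index $i$ such that $(d_i)_{xy}=1$. Homogeneous coherent algebras are the adjacency algebras of association schemes. The coherent algebra of a graph $X$ is the smallest one containing its adjacency matrix $d_X$.

The following lemma is well known, see \cite{lmr}.

\begin{lemma}
Let $u$ be a magic unitary.
\begin{enumerate}
\item For $d,d'\in M_n$, we have $du=ud'$ if and only if $u_{ax}u_{by}=0$ whenever $d_{ab}\neq d'_{xy}$.
\item The matrices $d$ for which such a $d'$ exists form a coherent algebra $\M(u)$. The map $d\mapsto d'$ is an injective $*$-morphism, which preserves $\circ$ and fixes $I,J$.
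\end{enumerate}
\end{lemma}

\begin{proof}
The two implications in (1) come from the following identities:
\begin{align*}
u_{ax}(du-ud')_{ay}u_{by}&=(d_{ab}-d'_{xy})u_{ax}u_{by},\\
(du-ud')_{ay}&=\sum_{b,x}(d_{ab}-d'_{xy})u_{ax}u_{by}.
\end{align*}
In (2), the assertions about $\circ$ follow from (1). The others follow from $d'=u^*du$ and $Ju=uJ$.
\end{proof}

A quantum permutation group $\G$ of degree $n$ is given by a $C^*$-algebra $\A$, generated by the entries of an $n\times n$ magic unitary $u$, with a comultiplication
$$\Delta(u_{ab})=\sum_xu_{ax}\otimes u_{xb}.$$
The $u_{ab}$ generate a dense Hopf $*$-algebra $\A_0$, with counit $\varepsilon$. The Haar state is a trace, faithful on $\A_0$, see \cite{wo}. We say that $\G$ is finite if $\dim\A<\infty$, and classical if $\A$ is commutative.

By Lemma 1.1, the scalar matrices commuting with $u$ form a coherent algebra ${\rm End}(u)$. We call $\G$ transitive if ${\rm End}(u)$ is homogeneous, and doubly transitive if it is spanned by $I,J$. For classical groups these are the usual notions.

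The quantum automorphism group of a graph $X$ is given by the universal magic unitary commuting with $d_X$, or equivalently with the coherent algebra of $X$. The same definition applies to any coherent algebra. We say that $X$ has quantum symmetry if this quantum group is not classical. Two graphs $X,Y$ are quantum isomorphic if $d_Xu=ud_Y$ for some magic unitary $u$, see \cite{at}, \cite{lmr}.

\section{Two invariants}

We write $\tr=\Tr/n$ and $\|T\|_2^2=\tr(T^*T)$. We denote by $\diag T$ the diagonal part of a matrix $T$.

\begin{definition}
Let $\M\subset M_n$ be a coherent algebra.
\begin{enumerate}
\item We set
$$\zeta=\frac1n\max_{x\neq x'}\#\{y\mid c(x,y)=c(x',y)\}.$$
\item We let $\hat\zeta\geq 0$ be the smallest number such that
$$\|\diag T\|_2^2\leq\hat\zeta\,\|T\|_2^2$$
for any matrix $T$ of trace zero which commutes with $\M$.
\item We set $s=\zeta+\hat\zeta$.
\end{enumerate}
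\end{definition}

A diagonal pair and an off-diagonal pair have different colours, so $\zeta<1$. A diagonal matrix commuting with $J$ is scalar, so $\hat\zeta<1$.

The integer $n\zeta$ is known as the indistinguishing number \cite{mp}, and goes back to Babai's work on primitive groups \cite{bab}. The matrix $K$ below is Godsil's average mixing matrix \cite{go}.

\begin{proposition}
Let $\M$ be a coherent algebra.
\begin{enumerate}
\item The number $n\zeta$ is the largest off-diagonal entry of $\sum_id_id_i^*$.
\item If $\M$ is commutative, with minimal projections $E_j$, then $\hat\zeta$ is the largest eigenvalue of $K=\sum_jE_j\circ\overline{E_j}$ on the vectors of sum zero.
\end{enumerate}
\end{proposition}

\begin{proof}
The first assertion is the definition. For the second one, the orthogonal projection onto the commutant of $\M$ is $\Phi(T)=\sum_jE_jTE_j$. The projections $\Phi$ and $\diag$ fix $I$, so they preserve the space of trace zero matrices. On this space their two products are adjoint to each other, and both have norm $\hat\zeta^{1/2}$. It remains to note that for a diagonal matrix $g$ with entries $g_x$ we have
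$$\|\Phi(g)\|_2^2=\frac1n\sum_{x,y}\overline{g_x}K_{xy}g_y.\qedhere$$
\end{proof}

A commutative coherent algebra is homogeneous, and we number its two bases so that $d_0=I$ and $E_0=J/n$. It is called pseudocyclic of type $k$ if all the other $d_i$ have row sums $k$, and all the other $E_j$ have rank $k$. Its number of classes is then $(n-1)/k$.

\begin{proposition}
If $\M$ is pseudocyclic of type $k$, then $\zeta=\hat\zeta=(k-1)/n$.
\end{proposition}

\begin{proof}
Write $d_i=\sum_j\theta_{ij}E_j$, and let $i,j\neq 0$. Computing $\Tr(E_jd_i^*)$ shows that the entries of $E_j$ on the pairs of colour $i$ are $\overline{\theta_{ij}}/n$. Its diagonal entries are $k/n$. The equalities $\Tr(E_j^2)=k$ and $\Tr(d_id_i^*)=nk$ now give, respectively,
$$\sum_{i\neq 0}|\theta_{ij}|^2=n-k,\qquad\sum_{j\neq 0}|\theta_{ij}|^2=n-k.$$

By the first formula, $\sum d_id_i^*$ acts as $n-k+1$ on the vectors of sum zero. Its diagonal entries are $n$, so it equals $(n-k+1)I+(k-1)J$.

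By the second formula, the off-diagonal entries of $K$ are $(n-k+1)/n^2$. Its row sums are $\sum_j(E_j)_{xx}=1$, so it acts as $(k-1)/n$ on the vectors of sum zero.
\end{proof}

The value of $\zeta$ here is standard, see \cite{mp}. Another easy case is when $\M$ consists of convolution operators on an abelian group of order $n$. The characters $\eta$ are then eigenvectors of $K$. Computing $\|\Phi(\eta)\|_2^2$ in the basis of characters gives
$$\hat\zeta=\frac1n\max_{\eta\neq 1}\#\{\xi\mid\xi\mbox{ and }\xi\eta\mbox{ lie in the same eigenspace of }\M\}.$$

We obtain the following list of examples.
\begin{enumerate}
\item The graph $X_n$ is pseudocyclic of type $n-1$, so $s=2-4/n$.
\item A conference graph is a strongly regular graph whose valency and two nontrivial multiplicities are $(n-1)/2$. Here $s=1-3/n$.
\item For $C_n$ the colours are the distances, and the eigenspaces are spanned by the pairs $\xi,\xi^{-1}$. Thus $s=2/n$ for $n$ odd, and $s=4/n$ for $n$ even.
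\item For $Q_m$, $m\geq 2$, colours and eigenspaces are both given by the Hamming weight. Thus $\zeta$ and $\hat\zeta$ are the maximum of $\binom{2j}{j}4^{-j}$ over $1\leq j\leq m/2$, and $s=1$.
\item Let $V=\F_q^m$, and consider on $V\times V^*$ the quadratic form $Q(v,\varphi)=\varphi(v)$. Let $\M_{m,q}$ be spanned by $I$ and the matrices $h(Q(x-y))$, with $h:\F_q\to\C$. For a nontrivial character $\psi$ of $\F_q$ and $\lambda\neq 0$, the Fourier transform of $\psi(\lambda Q)$ is $q^m\psi(-Q/\lambda)$. Hence $\M_{m,q}$ is a coherent algebra, and $Q$ is constant on the characters in each eigenspace. For $x\neq 0$ the equation $Q(y+x)=Q(y)$ defines an affine hyperplane, so $s\leq 2/q$.
\end{enumerate}

\section{A gradient estimate}

In this section $\M$ is a coherent algebra with $s\leq 1$. To $d\in M_n$ we associate the diagonal matrix
$$\tilde d=\sum_{x,y}d_{xy}\,e_{xx}\otimes e_{yy}\in M_n\otimes M_n.$$
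The norm $\|\cdot\|_2$ on $M_n\otimes M_n$ comes from $\tr\otimes\tr$.

\begin{lemma}
Assume that $F\in M_n\otimes M_n$ commutes with $d\otimes I$, $I\otimes d$ and $\tilde d$, for any $d\in\M$. Then $T=(\id\otimes\tr)F$ satisfies
$$\|T-\tr(T)I\|_2^2\leq s^2\,\|F-T\otimes I\|_2^2.$$
\end{lemma}

\begin{proof}
Write $F=\sum e_{xx'}\otimes F_{xx'}$. Each matrix $G_{xx'}=F_{xx'}-T_{xx'}I$ has trace zero and commutes with $\M$.

Let $x\neq x'$. Since $F$ commutes with the matrices $\tilde d$, the $(y,y)$ entry of $F_{xx'}$ vanishes unless $c(x,y)=c(x',y)$. Thus at most $\zeta n$ diagonal entries of $F_{xx'}$ are nonzero, and the Cauchy--Schwarz inequality gives
\begin{align*}
|T_{xx'}|^2&\leq\zeta\,\|\diag F_{xx'}\|_2^2\\
&=\zeta\left(|T_{xx'}|^2+\|\diag G_{xx'}\|_2^2\right)\\
&\leq\zeta\left(|T_{xx'}|^2+\hat\zeta\,\|G_{xx'}\|_2^2\right).
\end{align*}
We sum over $x\neq x'$ and divide by $n$:
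$$(1-\zeta)\|T-\diag T\|_2^2\leq\zeta\hat\zeta\,\|F-T\otimes I\|_2^2.$$

The matrix $T-\tr(T)I$ also has trace zero and commutes with $\M$. Its off-diagonal part is $T-\diag T$, so
$$(1-\hat\zeta)\|T-\tr(T)I\|_2^2\leq\|T-\diag T\|_2^2.$$

We combine the two inequalities. Since $\zeta\hat\zeta\leq s^2/4$ and $s\leq 1$, the resulting constant is
$$\frac{\zeta\hat\zeta}{(1-\zeta)(1-\hat\zeta)}=\frac{\zeta\hat\zeta}{1-s+\zeta\hat\zeta}\leq\left(\frac{s}{2-s}\right)^2\leq s^2.\qedhere$$
\end{proof}

We fix now a magic unitary $u$ on $H$, such that $\M\subset\M(u)$.

\begin{definition}
For $z\in B(H)$ we set $\alpha(z)=u(I\otimes z)u^*$, and
\begin{align*}
P(z)&=(\tr\otimes\id)\alpha(z)=\frac1n\sum_{a,b}u_{ab}zu_{ab},\\
\Gamma(z)&=P(z^*z)-P(z)^*P(z).
\end{align*}
\end{definition}

The map $P$ is unital and completely positive. It is one step of a random walk, and $\Gamma$ is the variance of this step. Indeed, with the notation $|Z|^2=Z^*Z$ we have
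$$\Gamma(z)=(\tr\otimes\id)\,|\alpha(z)-I\otimes Pz|^2.$$

\begin{lemma}
We have $\|z-Pz\|^2\leq n\|\Gamma(z)\|$. If $\|\Gamma(z_t)\|\to 0$ for a sequence $z_t$, then $\|u_{ab}z_t-z_tu_{ab}\|\to 0$ for any $a,b$.
\end{lemma}

\begin{proof}
Let $Z=\alpha(z)-I\otimes Pz$, and let $e\in\C^n$ and $\xi\in H$ be unit vectors. Completing $e$ to an orthonormal basis, we get $\|Z(e\otimes\xi)\|^2\leq n\|\Gamma(z)\|$.

If $e$ is constant, then $u$ and $u^*$ fix the vectors of $e\otimes H$. Thus $Z(e\otimes\xi)=e\otimes(z-Pz)\xi$, and the first assertion follows.

Letting $e$ range over the canonical basis, we see that the entries of $Z$ have norm at most $(n\|\Gamma(z)\|)^{1/2}$. Hence $\|\Gamma(z_t)\|\to 0$ implies $\|\alpha(z_t)-I\otimes z_t\|\to 0$. We conclude by multiplying on the right by $u$.
\end{proof}

\begin{theorem}
For any $z\in B(H)$ we have $\Gamma(Pz)\leq s^2P(\Gamma(z))$.
\end{theorem}

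\begin{proof}
Consider the unitary $W=u_{13}u_{23}$ in $M_n\otimes M_n\otimes B(H)$, whose entries are the products $u_{ax}u_{by}$. For $d\in\M$, Lemma 1.1 gives
$$(d\otimes I)W=W(d'\otimes I),\qquad(I\otimes d)W=W(I\otimes d'),\qquad\tilde d\,W=W\widetilde{d'}.$$
It follows that $d\otimes I$, $I\otimes d$ and $\tilde d$ commute with the operator
$$F=W(I\otimes I\otimes z)W^*.$$

We have $F=u_{13}\alpha(z)_{23}u_{13}^*$, so taking the trace on the second leg gives
$$T=(\id\otimes\tr\otimes\id)F=\alpha(Pz).$$
In particular $(\tr\otimes\id)T=P^2z$. We obtain the following two formulae:
\begin{align*}
(\tr\otimes\id)\,|T-I\otimes P^2z|^2&=\Gamma(Pz),\\
(\tr\otimes\tr\otimes\id)\,|F-T_{13}|^2&=P^2(|z|^2)-P(|Pz|^2)=P(\Gamma(z)).
\end{align*}

Let $\xi\in H$, and let $(\eta_j)$ be an orthonormal basis of $H$. Applying the functional $\langle\,\cdot\,\xi,\eta_j\rangle$ to the third leg of $F$ gives a matrix $F_j$ satisfying the assumptions of Lemma 3.1. We sum the resulting inequalities over $j$. By the two formulae above, the result is
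$$\langle\Gamma(Pz)\xi,\xi\rangle\leq s^2\langle P(\Gamma(z))\xi,\xi\rangle.\qedhere$$
\end{proof}

We apply this to a word length operator. Assume $s<1$, and set
$$D=\left\lfloor\frac{4+\log n}{1-s}\right\rfloor.$$
Given a unit vector $\Omega\in H$, let $H_m$ be spanned by the images of $\Omega$ under the products of at most $m$ entries of $u$. Let $\pi_m$ be the projection onto $H_m$, with $\pi_{-1}=0$. Since $1$ is a sum of entries of $u$, products of exactly $m$ entries suffice, and $\dim H_m\leq n^{2m}$.

\begin{proposition}
Let $z=\pi_0+\ldots+\pi_D$. Then $P^tz$ converges in norm to an operator $z_\infty$ which commutes with the entries of $u$. If $z_\infty$ is scalar, then $H=H_D$.
\end{proposition}

\begin{proof}
Both $u$ and $u^*$ map $\C^n\otimes H_m$ into $\C^n\otimes H_{m+1}$, so we have
$$I\otimes\pi_{m-1}\leq\alpha(\pi_m)\leq I\otimes\pi_{m+1}.$$
Summing over $m$ gives $\|\alpha(z)-I\otimes z\|\leq 1$. Thus $\|Pz-z\|\leq 1$, and
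$$\Gamma(z)=(\tr\otimes\id)\,|\alpha(z)-I\otimes z|^2-|Pz-z|^2\leq 1.$$

Theorem 3.1 now gives $\|\Gamma(P^tz)\|\leq s^{2t}$. From Lemma 3.2 and the fact that $P$ is a contraction, we get
$$\|P^{t+1}z-P^tz\|\leq\min(1,\sqrt n\,s^t).$$
Thus $z_\infty$ exists, and by Lemma 3.2 it commutes with the entries of $u$.

Let $t_0=\lceil\log n/(2-2s)\rceil$. Since $s\leq e^{s-1}$ we have $\sqrt n\,s^{t_0}\leq 1$, so
$$\|z-z_\infty\|\leq t_0+\frac1{1-s}\leq\frac{4+\log n}{2(1-s)}<\frac{D+1}2.$$

The operator $z$ acts as $D+1$ on $\Omega$, and as $0$ on $H_D^\perp$. If $H_D\neq H$, its distance to the scalars is therefore at least $(D+1)/2$, and $z_\infty$ cannot be scalar.
\end{proof}

\section{The main result}

\begin{theorem}
Let $\G$ be a quantum permutation group of degree $n$, and let $\M\subset{\rm End}(u)$ be a coherent algebra, with invariants $\zeta,\hat\zeta$.
\begin{enumerate}
\item If $\zeta+\hat\zeta<1$ then $\G$ is finite, and
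$$\dim\A\leq n^{(8+2\log n)/(1-\zeta-\hat\zeta)}.$$
\item If $\zeta+\hat\zeta=1$ then the discrete dual of $\G$ is amenable.
\end{enumerate}
In particular, this holds for the quantum automorphism group of any graph, with $\M$ the coherent algebra of the graph.
\end{theorem}

\begin{proof}
We let $\A$ act on the GNS space $H$ of the Haar state. Thus $\A_0\subset H$, and $\Omega=1$ is a cyclic vector.

(1) Call $z\in B(H)$ invariant if it preserves $\A_0$ and satisfies $\Delta z=(z\otimes\id)\Delta$ on $\A_0$. Evaluating this relation at $1$ and applying $\varepsilon\otimes\id$, we see that an invariant operator maps $\Omega$ into $\C\Omega$.

By the Peter--Weyl theory of \cite{wo}, $\A_0$ is the orthogonal direct sum of the coefficient coalgebras of the irreducible corepresentations. The space $H_m$ is the coefficient space of $u^{\otimes m}$, so it is a sum of such coalgebras. Hence each $\pi_m$ is invariant.

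If $z$ is invariant, then so is $Pz$. Indeed, let $f\in\A_0$, with $\Delta(f)=f_{(1)}\otimes f_{(2)}$ in Sweedler notation. Using $\sum_bu_{xb}u_{yb}=\delta_{xy}$, we get
\begin{align*}
\Delta((Pz)f)&=\frac1n\sum_{a,b,x,y}u_{ax}\,z(u_{ay}f_{(1)})\otimes u_{xb}u_{yb}f_{(2)}\\
&=\frac1n\sum_{a,x}u_{ax}\,z(u_{ax}f_{(1)})\otimes f_{(2)}\\
&=(Pz\otimes\id)\Delta(f).
\end{align*}

It follows that the operator $z_\infty$ of Proposition 3.1 maps $\Omega$ into $\C\Omega$. It commutes with $\A_0$, and $\Omega$ is cyclic, so it is scalar. Thus $H=H_D$, and $\dim\A_0\leq n^{2D}$. By density we have $\A=\A_0$.

(2) Let $z\in B(H)$. By Theorem 3.1 we have $\Gamma(P^tz)\leq P^{t-j}\Gamma(P^jz)$ for $0\leq j\leq t$. The right-hand sides form a telescoping sum, so
$$(t+1)\Gamma(P^tz)\leq P^{t+1}(|z|^2)-|P^{t+1}z|^2\leq\|z\|^2.$$

Let $E(z)$ be the weak limit of $P^tz$ along a fixed free ultrafilter. By Lemma 3.2, $E(z)$ lies in the commutant of $\A_0$. Also, $P$ is the identity on this commutant. Thus $E$ is a norm one projection onto the commutant, which is therefore injective, and so is the von Neumann algebra $L^\infty(\G)$ generated by $\A_0$.

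By a theorem of Ruan \cite{ru}, a compact quantum group with tracial Haar state and injective von Neumann algebra has amenable dual.
\end{proof}

The hypercubes show that the inequality in (1) has to be strict. The form $n^{O(\log n)}$ of the bound, for $s$ bounded away from $1$, cannot be improved either. Indeed, for fixed $q\geq 3$ the algebra $\M_{m,q}$ has $s\leq 2/3$ and $n=q^{2m}$. It commutes with the translations and with $GL(V)$, which generate a group of order at least $n^{m/2}$.

We turn now to prime degree. The arithmetic input is the theorem of Hanaki and Uno \cite{hu}: an association scheme on a prime number of points is commutative, its nontrivial valencies are all equal, and so are its nontrivial multiplicities. In our terms, any homogeneous coherent algebra in $M_p$ is pseudocyclic.

\begin{theorem}
The following quantum groups are finite.
\begin{enumerate}
\item The quantum automorphism group of a pseudocyclic algebra with at least two classes, and in particular that of any conference graph.
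\item Any quantum permutation group of prime degree which is transitive, but not doubly transitive.
\item The quantum automorphism group of a graph of prime order, neither complete nor edgeless, whose coherent algebra is homogeneous.
\end{enumerate}
\end{theorem}

\begin{proof}
In (1) the type satisfies $k\leq(n-1)/2$. Proposition 2.2 gives $s\leq 1-3/n$, and Theorem 4.1 applies.

In (2) we take $\M={\rm End}(u)$, and in (3) we take the coherent algebra of the graph. This algebra is homogeneous, and not spanned by $I,J$. By \cite{hu} it is pseudocyclic with at least two classes, and we conclude as in (1).
\end{proof}

With three or more classes we have $s<2/3$, so the order is at most $n^{24+6\log n}$.

Quantum symmetry and quantum isomorphism are undecidable for general graphs \cite{ds}, \cite{at}. This is no longer so below the threshold.

\begin{theorem}
Let $X$ be a graph on $n$ vertices with $\zeta+\hat\zeta<1$, and let $Y$ be any graph on $n$ vertices. If $d_Xu=ud_Y$ for a magic unitary whose entries act irreducibly on $H$, then $\dim H\leq n^{2D}$. For such graphs, there is an algorithm deciding whether $X$ has quantum symmetry, and whether $X,Y$ are quantum isomorphic.
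\end{theorem}

\begin{proof}
By Lemma 1.1, the coherent algebra of $X$ is contained in $\M(u)$. By irreducibility the operator $z_\infty$ of Proposition 3.1 is scalar, so $H=H_D$.

Irreducible representations separate the points of a $C^*$-algebra. Thus $X,Y$ are quantum isomorphic if and only if $d_Xu=ud_Y$ has a magic unitary solution in dimension at most $n^{2D}$. Likewise, $X$ has quantum symmetry if and only if there is such a solution for $Y=X$, with non-commuting entries. The algebraic number $s$ is computable, and hence so is an upper bound for $D$. Both questions are then sentences in the theory of the real field, which is decidable by Tarski's theorem.
\end{proof}

\section{Twisted examples}

We show here that no positive threshold on $\zeta+\hat\zeta$ can force commutativity. The construction is an instance of the twisting method of Musto, Reutter and Verdon \cite{mrv}, and is modelled on Schmidt's example related to $E_8$ \cite{sc2}.

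\begin{theorem}
Let $q\geq 4$ be a power of $2$. There is a homogeneous coherent algebra on $q^8$ points, with $\zeta+\hat\zeta\leq 2/q$, whose quantum automorphism group is finite and not classical.
\end{theorem}

\begin{proof}
Let $V=\F_q^4$, with basis $e_1,\ldots,e_4$, and let $\M=\M_{4,q}$. Let $\psi:\F_q\to\{\pm1\}$ be the character coming from the trace to $\F_2$. It satisfies $\psi(\lambda^2)=\psi(\lambda)$. On $\Lambda^2V$ we consider the bilinear form
$$\beta(\omega,\omega')=\omega_{12}\omega'_{34}+\omega_{13}\omega'_{24}+\omega_{14}\omega'_{23}.$$
The unitaries $T_\omega\delta_\eta=\psi(\beta(\omega,\eta))\delta_{\omega+\eta}$ on $\ell^2(\Lambda^2V)$ satisfy
$$T_\omega T_{\omega'}=\psi(\beta(\omega,\omega'))T_{\omega+\omega'}.$$

By the Pl\"ucker relation, $\beta$ is alternating on each subspace $v\wedge V$. Its restriction is therefore the polar form of a quadratic form $r_v$ on this subspace. Thus $T_v(a)=\psi(r_v(v\wedge a))T_{v\wedge a}$ is a representation of the additive group $V$. We write it as
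$$T_v(a)=\sum_{\varphi\in V^*}\psi(\varphi(a))\,p_{v,\varphi},$$
where the $p_{v,\varphi}$ are projections with sum $1$.

Define $\epsilon(v,v')\in\F_q$ as the square root of $r_v(v\wedge v')+r_{v'}(v\wedge v')$. For $a=\lambda(v+v')$ we have $v\wedge a=v'\wedge a=\lambda v\wedge v'$, and hence
$$T_v(a)=\psi(\lambda\epsilon(v,v'))T_{v'}(a).$$
We multiply by $p_{v,\varphi}$ on the left and by $p_{v',\varphi'}$ on the right. Since $\lambda$ is arbitrary, we get
$$p_{v,\varphi}p_{v',\varphi'}\neq 0\implies(\varphi+\varphi')(v+v')=\epsilon(v,v').$$

Consider the following magic unitary, indexed by $V\times V^*$:
$$w_{(v,\varphi),(v',\varphi')}=\delta_{vv'}\,p_{v,\varphi+\varphi'}.$$
If $w_{ax}w_{by}\neq 0$, and $x,y$ have first coordinates $v,v'$, then the above implication gives $Q(a-b)=Q(x-y)+\epsilon(v,v')$. By Lemma 1.1 we have $\M\subset\M(w)$.

Let $\mathcal N$ be the image of $\M$ under $d\mapsto d'$. This is a homogeneous commutative coherent algebra. The isomorphism $\M\to\mathcal N$ preserves both products, the adjoint and the $0$-$1$ bases. By Proposition 2.1, the two algebras have the same invariants $\zeta,\hat\zeta$. Thus $\mathcal N$ has $s\leq 2/q$, and its quantum automorphism group is finite by Theorem 4.1.

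Let $g$ be the permutation matrix of the translation by $(e_1,0)$. It commutes with $\M$, so the magic unitary
$$u_{xy}=\sum_{a,b}g_{ab}\,w_{ax}\otimes w_{by}$$
commutes with $\mathcal N$. The span of its entries contains the operators
$$S(v,a)=\sum_\varphi\psi(\varphi(a))\,u_{(v,0),(v+e_1,\varphi)}=T_v(a)\otimes T_{v+e_1}(a).$$
Choose $\lambda$ with $\psi(\lambda)=-1$. Then the two unitaries
$$S(0,e_2)=\pm\,1\otimes T_{e_1\wedge e_2},\qquad S(e_3,\lambda e_4)=\pm\,T_{\lambda e_3\wedge e_4}\otimes T_{\lambda(e_1+e_3)\wedge e_4}$$
anticommute, so the quantum group is not classical.
\end{proof}

\section{Subfactors}

Let $N\subset M$ be an irreducible inclusion of ${\rm II}_1$ factors. In this section $n$ denotes its index, a real number with $1<n<\infty$. Let
$$N=M_{-1}\subset M=M_0\subset M_1\subset M_2\subset\ldots$$
be the Jones tower, with trace $\tr$ and Jones projections $e_m\in M_m$. We denote by $E_B$ the trace preserving expectation onto a subalgebra $B$. We use standard facts about the tower and the principal graph, for which we refer to \cite{jo}, \cite{js}.

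\begin{definition}
Let $B$ be the commutant in $M_1$ of the $2$-box algebra $N'\cap M_1$. We let $\zeta(N\subset M)\geq 0$ be the smallest number such that
$$\|E_B(x)\|_2^2\leq\zeta(N\subset M)\,\|x\|_2^2$$
for any $x\in M$ with $E_N(x)=0$.
\end{definition}

The operator $E_ME_B$ on $L^2(M)$ is an $N$-bimodule map, so it is itself a $2$-box. The number $\zeta(N\subset M)$ is its norm on the complement of $L^2(N)$.

For $x$ as above we have $e_1xe_1=0$ and $\|e_1x\|_2^2=\|xe_1\|_2^2=\|x\|_2^2/n$. The expectation of $x$ onto the commutant of $e_1$ is thus $(1-e_1)x(1-e_1)$, of squared norm $(1-2/n)\|x\|_2^2$. This gives
$$\zeta(N\subset M)\leq 1-\frac2n,$$
with equality when the $2$-boxes are spanned by $1,e_1$. The assumption below is therefore automatic for $n<4$.

\begin{theorem}
If $\zeta(N\subset M)+\zeta(M\subset M_1)<1$, then $N\subset M$ has finite depth.
\end{theorem}

\begin{proof}
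Set $\zeta_m=\zeta(M_{m-1}\subset M_m)$. The norm of a bimodule map over a factor does not change when we cut down by a nonzero projection of that factor, so neither does $\zeta$. Cutting down $M_{m+1}\subset M_{m+2}$ by $e_{m+1}$ gives an inclusion isomorphic to $M_{m-1}\subset M_m$. Hence $\zeta_{m+2}=\zeta_m$. With $\rho_m=\zeta_m/(1-\zeta_m)$, the product $\rho=\rho_m\rho_{m+1}$ does not depend on $m$, and our assumption says that $\rho<1$.

Let $\Lambda$ be the adjacency matrix of the principal graph, and let $\mu$ be its standard weight vector, so that $\Lambda\mu=\sqrt n\,\mu$. We consider the Markov operator
$$Pf(a)=\sum_b\frac{\Lambda_{ab}\,\mu_b}{\sqrt n\,\mu_a}\,f(b),$$
and for real $f$ we set $\Gamma(f)=P(f^2)-(Pf)^2$. For adjacent vertices we have $\mu_a\leq\sqrt n\,\mu_b$, so the nonzero transition probabilities are at least $1/n$.

The minimal central projections of $N'\cap M_m$ are indexed by the vertices reached from the root by a walk of length $m+1$. A function $f$ on the vertices thus defines a central element $f_m\in N'\cap M_m$. A minimal projection at the vertex $b$ has trace $\mu_bn^{-(m+1)/2}$, and this gives
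$$E_{M_{m-1}}(f_m)=(Pf)_{m-1}.$$

Fix a vertex $a$, with corresponding central projection $p\in N'\cap M_{m-1}$ for some $m\geq 0$. We set
$$F=(f_{m+1}-P^2f(a))p,\qquad x=E_{M_m}(F)=((Pf)_m-P^2f(a))p.$$
We have $E_{M_{m-1}}(x)=0$. Also, $F$ belongs to the commutant $B$ of $M_{m-1}'\cap M_{m+1}$ in $M_{m+1}$. Therefore
$$\|x\|_2^2=\langle x,F\rangle=\langle E_B(x),F\rangle\leq\sqrt{\zeta_m}\,\|x\|_2\|F\|_2.$$
On the other hand, we have
$$\|x\|_2^2=\tr(p)\,\Gamma(Pf)(a),\qquad\|F\|_2^2-\|x\|_2^2=\tr(p)\,P\Gamma(f)(a).$$
We get $\Gamma(Pf)(a)\leq\rho_mP\Gamma(f)(a)$. Applying this twice gives
$$\Gamma(P^2f)\leq\rho\,P^2\Gamma(f).$$

Now let $\ell$ be the distance to the root, and let $g_t=P^{2t}\ell$. We have $\Gamma(\ell)\leq 1$, so $\Gamma(g_t)\leq\rho^t$. If $a$ is a neighbour of $b$, then $|g_t(a)-Pg_t(b)|^2\leq n\rho^t$. Thus for any two vertices $a,a'$ with a common neighbour we have
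$$|g_t(a)-g_t(a')|\leq 2\sqrt{n\rho^t}.$$

In particular $|g_{t+1}-g_t|\leq 2\sqrt{n\rho^t}$ everywhere. Hence $g_t$ converges to a function which differs from $\ell$ by a bounded amount, and which is constant on the vertices of each parity. Thus $\ell$ is bounded, and the depth is finite.
\end{proof}

\begin{thebibliography}{99}
\bibitem{at} A. Atserias, L. Man\v cinska, D.E. Roberson, R. \v S\'amal, S. Severini and A. Varvitsiotis, Quantum and non-signalling graph isomorphisms, {\em J. Combin. Theory Ser. B} {\bf 136} (2019), 289--328.
\bibitem{bab} L. Babai, On the order of uniprimitive permutation groups, {\em Ann. of Math.} {\bf 113} (1981), 553--568.
\bibitem{be} D. Bakry and M. \'Emery, Diffusions hypercontractives, {\em Lecture Notes in Math.} {\bf 1123} (1985), 177--206.
\bibitem{ba1} T. Banica, Symmetries of a generic coaction, {\em Math. Ann.} {\bf 314} (1999), 763--780.
\bibitem{ba2} T. Banica, Quantum automorphism groups of small metric spaces, {\em Pacific J. Math.} {\bf 219} (2005), 27--51.
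\bibitem{ba3} T. Banica, Quantum automorphism groups of homogeneous graphs, {\em J. Funct. Anal.} {\bf 224} (2005), 243--280.
\bibitem{bbc} T. Banica, J. Bichon and G. Chenevier, Graphs having no quantum symmetry, {\em Ann. Inst. Fourier} {\bf 57} (2007), 955--971.
\bibitem{hyp} T. Banica, J. Bichon and B. Collins, The hyperoctahedral quantum group, {\em J. Ramanujan Math. Soc.} {\bf 22} (2007), 345--384.
\bibitem{bj} D. Bisch and V.F.R. Jones, Singly generated planar algebras of small dimension, {\em Duke Math. J.} {\bf 101} (2000), 41--75.
\bibitem{ch} A. Chassaniol, Study of quantum symmetries for vertex-transitive graphs using intertwiner spaces, {\tt arXiv:1904.00455}.
\bibitem{ds} J. van Dobben de Bruyn and W. Slofstra, An Adian--Rabin theorem for quantum automorphism groups of graphs, {\tt arXiv:2610.40590}.
\bibitem{go} C. Godsil, Average mixing of continuous quantum walks, {\em J. Combin. Theory Ser. A} {\bf 120} (2013), 1649--1662.
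\bibitem{hu} A. Hanaki and K. Uno, Algebraic structure of association schemes of prime order, {\em J. Algebraic Combin.} {\bf 23} (2006), 189--195.
\bibitem{jo} V.F.R. Jones, Index for subfactors, {\em Invent. Math.} {\bf 72} (1983), 1--25.
\bibitem{js} V.F.R. Jones and V.S. Sunder, Introduction to subfactors, LMS Lecture Notes 234, Cambridge University Press (1997).
\bibitem{lmp} S. Liu, F. M\"unch and N. Peyerimhoff, Bakry--\'Emery curvature and diameter bounds on graphs, {\em Calc. Var. Partial Differential Equations} {\bf 57} (2018), art. 67.
\bibitem{lmr} M. Lupini, L. Man\v cinska and D.E. Roberson, Nonlocal games and quantum permutation groups, {\em J. Funct. Anal.} {\bf 279} (2020), 108592.
\bibitem{ma} M.F. Marashdeh, Two-basepoint Terwilliger algebras and the quantum symmetry of prime-order circulants, {\tt arXiv:2609.00462}.
\bibitem{mrv} B. Musto, D. Reutter and D. Verdon, The Morita theory of quantum graph isomorphisms, {\em Comm. Math. Phys.} {\bf 365} (2019), 797--845.
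\bibitem{mp} M. Muzychuk and I. Ponomarenko, On pseudocyclic association schemes, {\em Ars Math. Contemp.} {\bf 5} (2012), 1--25.
\bibitem{rs} D.E. Roberson and S. Schmidt, Solution group representations as quantum symmetries of graphs, {\em J. London Math. Soc.} {\bf 106} (2022), 3379--3410.
\bibitem{ru} Z.-J. Ruan, Amenability of Hopf von Neumann algebras and Kac algebras, {\em J. Funct. Anal.} {\bf 139} (1996), 466--499.
\bibitem{sc1} S. Schmidt, On the quantum symmetry of distance-transitive graphs, {\em Adv. Math.} {\bf 368} (2020), 107150.
\bibitem{sc2} S. Schmidt, Quantum isomorphic strongly regular graphs from the $E_8$ root system, {\em Algebr. Comb.} {\bf 7} (2024), 515--528.
\bibitem{vv} S. Vaes and M. Valvekens, Property (T) discrete quantum groups and subfactors with triangle presentations, {\em Adv. Math.} {\bf 345} (2019), 382--428.
\bibitem{wa} S. Wang, Quantum symmetry groups of finite spaces, {\em Comm. Math. Phys.} {\bf 195} (1998), 195--211.
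\bibitem{wz} M. Wirth and H. Zhang, Curvature-dimension conditions for symmetric quantum Markov semigroups, {\tt arXiv:2105.08303}.
\bibitem{wo} S.L. Woronowicz, Compact matrix pseudogroups, {\em Comm. Math. Phys.} {\bf 111} (1987), 613--665.
\end{thebibliography}

\end{document}
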